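\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title[The largest displacement in random matching]{The largest displacement in the two-dimensional random matching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random matching, optimal transport, log-correlated fields, high points}

\begin{abstract}
We consider the optimal transport, for the quadratic cost, of the uniform measure on the two-dimensional torus to $N$ independent uniform points. We prove that the largest distance over which mass is moved equals $(2\log N-\log\log N+O(1))/(4\sqrt{\pi N})$, where the $O(1)$ term is tight. We also prove that $N$ times the cost, centred by $(\log N)/4\pi$, converges in law together with its expectation. The proofs compare the displacement with a log-correlated vector field, set its coarsest scales aside, and control the remaining scales by second moments.
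\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model}
Let $X_1,X_2,\dots$ be independent uniform points on the torus $\R^2/\Z^2$, whose distance we denote by $d$. Among the maps of the torus that send area $1/N$ to each of $X_1,\dots,X_N$, there is an a.e.\ unique one, $T_N$, which minimises the mean square displacement. We are interested in the largest displacement and in the normalised cost,
\begin{equation}
M_N=\operatorname*{ess\,sup}_y d(y,T_N(y)),\qquad \mathcal C_N=N\int d(y,T_N(y))^2\,dy .
\end{equation}

It goes back to Ajtai, Koml\'os and Tusn\'ady \cite{AKT} that $\mathcal C_N$ is of order $\log N$. By linearising the Monge--Amp\`ere equation, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted that the displacement is close to a regularisation of the Newtonian force exerted by the points. This force is a log-correlated vector field. The resulting prediction $\E\,\mathcal C_N\sim(\log N)/4\pi$ was proved in \cite{AST}. The approximation of the map itself was justified in $L^2$ in \cite{AGT}, and near a given point, down to the microscopic scale, in \cite{GHO,GH}.

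Less is known about the large values of the displacement. Leighton and Shor \cite{LS} showed that the smallest possible value of the largest displacement, over all transport maps, is of order $(\log N)^{3/4}/\sqrt N$. This bounds $M_N$ from below. The estimates of \cite{GHO,GH} and a union bound give a polylogarithmic upper bound for $\sqrt N M_N$. To our knowledge the order of $M_N$ has not been determined. In particular, one may ask whether $T_N$ attains the Leighton--Shor rate.

\subsection{Main results}
We determine $M_N$ up to a multiple of the typical spacing between the points.

\begin{theorem}\label{thm:max}
The random variables
\begin{equation}
\sqrt N\,M_N-\frac{1}{2\sqrt\pi}\Big(\log N-\frac12\log\log N\Big),\qquad N\ge3,
\end{equation}
form a tight family.
\end{theorem}

Thus $T_N$ misses the Leighton--Shor rate by a factor of order $(\log N)^{1/4}$. A scalar log-correlated field would have $3/4$ in place of $1/2$. The difference comes from the freedom in the direction of the displacement, as for planar branching Brownian motion \cite{Mal}.

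The same comparison identifies the next term in the cost.

\begin{theorem}\label{thm:cost}
There is a constant $c_*$ such that $\E\,\mathcal C_N=\frac{1}{4\pi}\log N+c_*+O(N^{-1/100})$. Moreover,
\begin{equation}
\mathcal C_N-\frac{\log N}{4\pi}\ \longrightarrow\ c_*+\sum_{q\in(\Z^2\setminus\{0\})/\pm}\frac{\mathsf E_q-1}{2\pi^2|q|^2}\qquad\text{in law},
\end{equation}
where the $\mathsf E_q$ are independent exponential variables of mean one.
\end{theorem}

A constant term was predicted in \cite{CLPS,BCC}. The best earlier error bounds that we know are $O(\sqrt{\log N\log\log N})$ in \cite{AG} and $O(\log\log N)$ in \cite{GHO2}. The corresponding limit law for the linearised cost is due to Ledoux \cite{Led}.

We do not prove that the variables in Theorem \ref{thm:max} converge in law. Our argument also uses that one of the two measures is uniform, in Proposition \ref{prop:lin}. With two samples the variance of the field doubles, which suggests the following.

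\begin{conjecture}
In the optimal quadratic matching of two independent samples of size $N$, the longest edge has length $(\log N-\frac12\log\log N+O(1))/\sqrt{2\pi N}$ with a tight $O(1)$ term.
\end{conjecture}

\subsection{Outline of the proof}
We use the strategy by which Arguin, Hartung and Kistler \cite{AHK}, following \cite{GKS}, treated the high points of a random model of the zeta function. One writes the field as a log-correlated part plus an error, and separates the $r$ coarsest scales. A barrier and a branching approximation then show that the finer scales produce high points in a concentrated way, with a relative variance that is exponentially small in $r$.

In \cite{AHK} the error converges uniformly, by \cite{SW}. Here it lives on the finest scale, is not bounded uniformly in space, and is correlated with the field. Section \ref{sec:comp} shows that it is almost local and has exponential moments of all orders. The deterministic input is a variant of the linearisation theorem of \cite{GHO}, for which we give a short proof. Section \ref{sec:first} contains the first moment estimates, and Section \ref{sec:second} the concentration of the number of high points. Theorem \ref{thm:max} follows in Section \ref{sec:max}. In Section \ref{sec:cost} we apply the separation of scales to the cost: the coarse scales carry the limit law, and the fine ones concentrate.

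Throughout, $N$ is large and $B(x,R)$ is a closed disc. The positive constants $c,C$ may change from line to line and never depend on $N$. A family of random variables $\xi$ is \emph{light} if $\sup\E e^{\lambda|\xi|}<\infty$ for every $\lambda>0$. By Jensen's inequality, convex combinations of light variables are light.

\section{Comparison with a log-correlated field}\label{sec:comp}

From now on we multiply all lengths by $L=\sqrt N$, and we identify measures on $\R^2/L\Z^2$ with periodic measures on $\R^2$. Let $\mu=\sum_{i\le N}\delta_{LX_i}$. By \cite{CE} there is a convex function $\Phi$ on $\R^2$ such that $\Phi(y)-|y|^2/2$ is periodic, $\nabla\Phi$ pushes $\Leb$ to $\mu$, and $D(y)=\nabla\Phi(y)-y$ is the displacement of the optimal map. Put $\Gamma=\{(y,x):x\in\partial\Phi(y)\}$. Both projections of $\Gamma$ are onto $\R^2$. Subgradients are convex combinations of limits of gradients, so
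\begin{equation}\label{eq:MG}
\sqrt N\,M_N=\|D\|_\infty=\sup_{(y,x)\in\Gamma}|x-y| .
\end{equation}

\subsection{A deterministic estimate}
A \emph{dyadic square} is a set $2^iL(q+[0,1)^2)$ with $i\in\Z$ and $q\in\Z^2$. Let $\rho,\gamma\ge1$. A periodic measure $\nu$ is \emph{$(\rho,\gamma)$-regular at $x_0$} if every dyadic square $Q$ of side $R\in[\rho,L)$ satisfies
\begin{equation}\label{eq:reg}
|\nu(Q)-R^2|\le\gamma\rho^{3/4}R^{9/8}\big(R+\operatorname{dist}(x_0,Q)\big)^{1/8}.
\end{equation}
For $\nu=\mu$ the left side vanishes when $R\ge L$. In this subsection we assume that $\mu$ is $(\rho,\gamma)$-regular at $x_0$, and we fix $y_0$ with $(y_0,x_0)\in\Gamma$.

\begin{lemma}\label{lem:test}
If $f$ is Lipschitz and supported in $B(x,R)$ with $R\ge\rho$, then
\[
\Big|\int f\,d(\mu-\Leb)\Big|\le C\gamma\,\Lip(f)\,\rho^{3/4}R^{17/8}(R+|x-x_0|)^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $f_s$ be obtained by averaging $f$ over the dyadic squares of side $s$. Take dyadic sides $s_0\in[\rho,2\rho)$ and $s_1\in[R,2R)$, and write
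\[
f=(f-f_{s_0})+\sum_{s_0\le s<s_1}(f_s-f_{2s})+f_{s_1}.
\]
A term with index $s$ is bounded by $Cs\Lip(f)$ and is supported on $C(R/s)^2$ squares of side $s$ in $B(x,CR)$. All terms but the first are constant on these squares, and we apply \eqref{eq:reg}. For the first term we use $\mu(Q)+\Leb(Q)\le C\gamma\rho^{15/8}(R+|x-x_0|)^{1/8}$. In each case the contribution is at most $C\gamma\Lip(f)R^2\rho^{3/4}s^{1/8}(R+|x-x_0|)^{1/8}$. Now sum over $s$.
\end{proof}

The next lemma is proved by compactness, in the manner of \cite{AL,Sim}.

\begin{lemma}\label{lem:osc}
For all $(y,x)\in\Gamma$,
\[
|(x-y)-(x_0-y_0)|\le C_\gamma\,\rho^{3/4}\big(\rho+\min(|x-x_0|,|y-y_0|)\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Translate source and target separately, and divide lengths by $\rho$ and masses by $\rho^2$. We may then assume $x_0=y_0=0$ and $\rho=1$. By Minty's theorem \cite{Min}, each $m\in\R^2$ is the midpoint of exactly one pair $(m-V(m),m+V(m))\in\Gamma$. Monotonicity of $\Gamma$ says that $V$ is $1$-Lipschitz. Moreover $V(0)=0$ and $V$ is bounded. Hence
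\[
\Lambda=\sup_{m\ne m'}\frac{|V(m)-V(m')|}{|m-m'|^{1/8}(1+|m|+|m'|)^{1/8}}<\infty .
\]
It suffices to prove $\Lambda\le C_\gamma$. Indeed, this gives $|V(m)|\le C_\gamma(1+|m|)^{1/4}$, and we have $|m|\le\min(|x|,|y|)+|V(m)|$.

Suppose that $\Lambda_i\to\infty$ along a sequence of examples with the same $\gamma$. Choose $m_i,m_i'$ for which the quotient is at least $\Lambda_i/2$. Put $R_i=|m_i-m_i'|$ and $|V_i(m_i)-V_i(m_i')|=\kappa_iR_i$. Then $0<\kappa_i\le1$, and therefore $R_i\to\infty$. The functions
\[
v_i(z)=\frac{V_i(m_i+R_iz)-V_i(m_i)}{\kappa_iR_i}
\]
satisfy $|v_i(z)-v_i(z')|\le2|z-z'|^{1/8}(2+|z|+|z'|)^{1/8}$. Along a subsequence, $\kappa_i\to\kappa$ and $v_i\to v$ locally uniformly. Here $v(0)=0$, $|v(z)|\le C(1+|z|)^{1/4}$, and $|v|=1$ at some point of the unit circle. We obtain a contradiction by showing that $v=0$.

Centre the source at $m_i-V_i(m_i)$ and the target at $m_i+V_i(m_i)$, and divide lengths by $R_i$. This gives a convex function $\Phi_i$, normalised by $\Phi_i(0)=0$, whose subdifferential consists of the pairs $(y,x)=(z-\kappa_iv_i(z),z+\kappa_iv_i(z))$. For such a pair, $1+|x|$, $1+|y|$ and $1+|z|$ are comparable, uniformly in $i$. Since $|m_i+V_i(m_i)|\le2|m_i|$, Lemma \ref{lem:test} yields, for $f\in C_c^\infty(\R^2)$,
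\begin{equation}\label{eq:blow}
\Big|\int\big(f(\nabla\Phi_i(y))-f(y)\big)dy\Big|\le C_{f,\gamma}R_i^{-7/8}(R_i+|m_i|)^{1/8}\le C_{f,\gamma}\frac{\kappa_i}{\Lambda_i}.
\end{equation}
The integrand vanishes outside a compact set that does not depend on $i$.

Suppose $\kappa=0$. The gradient fields $(\nabla\Phi_i-\mathrm{id})/\kappa_i$ converge to $2v$ in $L^\infty_{\rm loc}$, so $\operatorname{curl}v=0$. Dividing \eqref{eq:blow} by $\kappa_i$ gives $\int\nabla f\cdot v=0$, so $\operatorname{div}v=0$. Thus $v$ is harmonic and sublinear, and $v=0$.

Suppose $\kappa>0$. Along a subsequence, $\Phi_i\to\Phi_\infty$ locally uniformly and $\nabla\Phi_i\to\nabla\Phi_\infty$ a.e. We have $|\nabla\Phi_\infty(y)-y|\le C(1+|y|)^{1/4}$, and $\nabla\Phi_\infty$ preserves $\Leb$ by \eqref{eq:blow}. The Legendre transform of $\Phi_\infty$ is therefore a finite convex Alexandrov solution of $\det\nabla^2\Psi=1$ on $\R^2$. By J\"orgens' theorem every such solution is a quadratic polynomial; see \cite{Jor} and \cite[Section 4.3]{Fig}. The growth bound and $0\in\partial\Phi_\infty(0)$ force $\nabla\Phi_\infty=\mathrm{id}$. Since $z+\kappa v(z)\in\partial\Phi_\infty(z-\kappa v(z))$, we again get $v=0$.
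\end{proof}

Fix a smooth nonincreasing function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
\[
K(z)=\frac{z}{2\pi|z|^2},\quad \chi_R(z)=\chi(|z|/R),\quad F_R=K(\chi_{2R}-\chi_R),\quad \eta_R(z)=-\frac{\chi'(|z|/R)}{2\pi R|z|}.
\]
Then $\eta_R$ is a radial probability density. The field $F_R$ is odd, curl-free and supported in $B(0,4R)$, and $\operatorname{div}F_R=\eta_R-\eta_{2R}$. The force exerted by the points, regularised at scale $s$, is
\[
H_s(x)=\sum_{i\ge0}h_{2^is}(x),\qquad\text{where}\quad h_R(x)=\int F_R(z-x)\,\mu(dz).
\]
Let $\omega_q=N^{-1/2}\sum_{j\le N}e^{2\pi iq\cdot X_j}$. Poisson summation and $\widehat F_R(\xi)=R\widehat F_1(R\xi)$ give
\begin{equation}\label{eq:four}
h_R(x)=\frac1L\sum_{q\ne0}\widehat F_R(q/L)\,\omega_q\,e^{-2\pi iq\cdot x/L},\qquad
\|h_R\|_\infty\le C\frac{L^2}{R^2}\sum_{q\ne0}\frac{|\omega_q|}{|q|^3}.
\end{equation}
In particular the series for $H_s$ converges.

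\begin{proposition}\label{prop:lin}
For all $s\ge\rho$, and all $(y,x)\in\Gamma$ with $|x-x_0|\le2$,
\[
|\eta_s*D(y_0)-H_s(x_0)|\le C_\gamma\rho^{3/2}s^{-1/2},\qquad |x-y-H_\rho(x_0)|\le C_\gamma\rho .
\]
\end{proposition}

\begin{proof}
Let $U(y)=D(y_0+y)-(x_0-y_0)$ and $R\ge\rho$. Since $\int F_R=0$,
\[
h_R(x_0)=\int\big(F_R(y+U(y))-F_R(y)\big)dy .
\]
Only those $y$ with $\min(|y|,|y+U(y)|)\le4R$ contribute. For them Lemma \ref{lem:osc} gives $|U(y)|\le C_\gamma\rho^{3/4}R^{1/4}$, so they fill an area of at most $C_\gamma R^2$. As $|\nabla^2F_R|\le CR^{-3}$, Taylor's formula shows that $h_R(x_0)=\int(\nabla F_R)U+O(\rho^{3/2}R^{-1/2})$. Both $F_R$ and $U$ are gradients, so two integrations by parts give
\[
\int(\nabla F_R)U=\int(\operatorname{div}F_R)U=\eta_R*D(y_0)-\eta_{2R}*D(y_0).
\]
Since $D$ is the gradient of a bounded function, $\eta_R*D\to0$ as $R\to\infty$. Summing over $R=2^is$ proves the first bound. The second follows from the case $s=\rho$ and Lemma \ref{lem:osc}.
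\end{proof}

\subsection{Definition of the increments}
Let $N'$ be an independent Poisson variable of mean $N$. Then $\Pi=\sum_{i\le N'}\delta_{LX_i}$ is a Poisson process of intensity one on the torus, and
\begin{equation}\label{eq:camp}
\E\exp\Big(\int f\,d(\Pi-\Leb)\Big)=\exp\Big(\int(e^f-1-f)\Big)\le\exp\big(\|f\|_2^2\,e^{\|f\|_\infty}\big).
\end{equation}
Let $\X$ be the square grid of mesh $L/\lfloor L\rfloor$ on the torus. Fix an integer $r\ge4$, the number of coarse scales that we set aside, and put $n=\lfloor\log L\rfloor-r$. Constants do not depend on $r$ unless we say so.

We use a concentric decomposition, in the spirit of \cite{BL}. For $x\in\X$ and $1\le k\le n$ let
\[
A_k=\{z:e^{n-k}<|z-x|\le e^{n-k+1}\},\qquad Y_k(x)=4\sqrt\pi\int_{A_k}K(z-x)\,\Pi(dz).
\]
Put $S_k(x)=Y_1(x)+\dots+Y_k(x)$. The increments are independent, rotation invariant and light, and each has covariance $4\,\mathrm{Id}$. We also put $A_0=\{e^n<|z-x|\le e^{n+3}\}$ and $A_{n+1}=B(x,1)$.

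\begin{lemma}\label{lem:chain}
Let $\X'\subset\X$ have diameter at most $C_0R$. Let $f_x$, $x\in\X'$, be functions with $\|f_x-f_{x'}\|_2^2+\|f_x-f_{x'}\|_\infty^2\le C_0|x-x'|/R$. Then $\max_{x,x'\in\X'}|\int(f_x-f_{x'})\,d(\Pi-\Leb)|$ is light, with bounds that depend only on $C_0$.
\end{lemma}

\begin{proof}
Take $2^{-i}C_0R$-nets of $\X'$ with at most $C4^i$ points, starting from a single point. Link each point of the net $i+1$ to a nearest point of the net $i$. Let $m_i$ be $2^{i/2}$ times the largest increment along these links. By \eqref{eq:camp}, $\E e^{\lambda m_i}\le C_\lambda4^i$. Jensen's inequality shows that the variables $2^{-i/4}m_i$ are light. The maximum is at most $2\sum_i2^{-i/2}m_i$.
\end{proof}

\begin{lemma}\label{lem:xi}
For $x\in\X$ there are light variables $\xi_l=\xi_l(x)\ge0$, $0\le l\le n+1$, with the following properties. Each $\xi_l$ is a function of $\Pi|_{A_l}$, we have $|Y_l(x)|\le\xi_l$ for $1\le l\le n$, and
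\begin{equation}\label{eq:xi}
|S_k(x')-S_k(x)|\le\sum_le^{-|k-l|/4}\xi_l\qquad\text{for }0\le k\le n,\ x'\in\X\cap B(x,e^{n-k+2}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $k$, put $R_l=e^{n-l}$, and write $S_k(x')=\int f_{x'}\,d(\Pi-\Leb)$, where $f_{x'}$ is the truncated kernel. Take two admissible points $x',x''$ at distance $\delta\ge1$. On $A_l$ both kernels are bounded by $C/\max(R_k,R_l)$. Where neither vanishes, they differ by at most $C\delta/\max(R_k,R_l)^2$. The part of $A_l$ where exactly one vanishes has area at most $C\delta R_l$. Hence the squared $L^2$ and $L^\infty$ norms of $(f_{x'}-f_{x''})\1_{A_l}$ are at most
\[
C\delta R_l/\max(R_k,R_l)^2=Ce^{-|k-l|}\delta/R_k .
\]
By Lemma \ref{lem:chain}, the variables $\xi_{k,l}=e^{|k-l|/2}\max_{x'}|\int_{A_l}(f_{x'}-f_x)\,d(\Pi-\Leb)|$ are light. Take $\xi_l=|Y_l(x)|+\sum_ke^{-|k-l|/4}\xi_{k,l}$, with $Y_0=Y_{n+1}=0$.
\end{proof}

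\subsection{The error term}
We call $\Xi\ge0$ a \emph{local error at $(x,k)$} if $\Xi\le\sup_{j\ge1}\Xi_j$, where $\Xi_j\ge0$ is a function of the restriction of $\Pi$ to $B(x,e^{n-k+j})$ and
\begin{equation}\label{eq:loc}
\E\big[e^{\lambda\Xi_j};\,\Xi_j>0\big]\le C_\lambda e^{-\lambda j}\qquad\text{for all }\lambda>0,
\end{equation}
uniformly in $N,x,k,j$. We may always take $\Xi_1\ge1$. A constant multiple of a local error is a local error.

For example, the right side of \eqref{eq:xi} is a local error at $(x,k)$. To see this, take $\Xi_1=C(1+\sum_{l\ge k}e^{-(l-k)/4}\xi_l)$, take $\Xi_{k-l+3}=C\xi_l\1\{\xi_l>e^{(k-l)/8}\}$ for $0\le l<k$, and let the other $\Xi_j$ vanish.

\begin{proposition}\label{prop:comp}
There are local errors $\Xi(x)$ at $(x,n)$, $x\in\X$, with the following property. For every $\epsilon>0$ there is $C_*=C_*(\epsilon,r)$ such that, for large $N$ and with probability at least $1-\epsilon$,
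\[
|4\sqrt\pi\,(x-y)-S_n(x_0)|\le C_*\Xi(x_0)\qquad\text{for all }x_0\in\X,\ (y,x)\in\Gamma\text{ with }|x-x_0|\le2 .
\]
\end{proposition}

\begin{proof}
Let $R_*$ be the power of two in $(L/32,L/16]$. Let $\rho(x)\ge1$ be the smallest power of two such that $\Pi$ is $(\rho(x),1)$-regular at $x$. For $\rho\le R_*$ put
\[
\beta_\rho(x)=\int_{|z-x|>1}(K\chi_\rho)(z-x)\,\Pi(dz).
\]
By \eqref{eq:camp}, $\E e^{\lambda|\beta_\rho(x)|}\le(2\rho)^{C_\lambda}$. Define $\Xi(x)=\rho(x)+|\beta_{\rho(x)}(x)|$ if $\rho(x)\le R_*$, and $\Xi(x)=1$ otherwise.

We first check that this is a local error. Let $E_{j,\rho}$ be the event that $\Pi$ violates \eqref{eq:reg} at $x$, with $\gamma=1$, on a square of side $R\in[\rho,L)$ such that $e^{j-1}<4(R+\operatorname{dist}(x,Q))\le e^j$. There are at most $Ce^{2j}$ such squares, and they lie in $B(x,e^j)$. Bernstein's inequality
\begin{equation}\label{eq:bern}
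\P(|\Pi(Q)-R^2|>Ru)\le2\exp(-c\min(u^2,Ru))
\end{equation}
gives $\P(E_{j,\rho})\le Ce^{2j}\exp(-c\rho^{15/8}e^{j/8})$. If $\rho(x)=2\rho\ge2$, then $E_{j,\rho}$ occurs for some $j\ge2$. We may therefore take $\Xi_1=1+|\beta_1(x)|$ and
\[
\Xi_j=\max_\rho\ \1_{E_{j,\rho}}\big(2\rho+|\beta_{2\rho}(x)|\big),\qquad j\ge2,
\]
where $\rho$ runs over the powers of two in $[1,\min(e^j/4,R_*/2)]$. The Cauchy--Schwarz inequality gives \eqref{eq:loc}. The bound on $\P(E_{j,\rho})$ also shows that $\max_{x\in\X}\rho(x)\le R_*$ with probability tending to one.

Next we compare $\mu$ with $\Pi$. Let $a\ge1$ and $\nu=|\mu-\Pi|$. With probability at least $1-a^{-2}$ we have $|N-N'|\le aL$. Given such a value of $N'$, a dyadic square of side $R\in[1,L]$ satisfies $\P(\nu(Q)\ge t\mid N')\le(eaR^2/Lt)^t$. Take $t=30(R^{1/2}+aR^2/L)$. The bound is at most $(aL^{-1/2})^{30}$ if $R\le L^{1/4}$, and at most $\exp(-L^{1/8})$ otherwise. Hence, outside a further event of probability $o(1)$, we have $\nu(Q)\le30(R^{1/2}+aR^2/L)$ for all these squares. Then, for every $x\in\X$, the measure $\mu$ is $(\rho(x),31+30a)$-regular at $x$, and
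\begin{equation}\label{eq:nu}
\int_{1\le|z-x|\le L/8}|z-x|^{-1}\nu(dz)\le Ca .
\end{equation}

By Proposition \ref{prop:lin} it remains to compare $H_\rho(x)$ with $S_n(x)$ for $\rho=\rho(x)$. Let $f=K(\chi_{R_*}-\1_{B(0,e^n)})$. We have $H_\rho-H_{R_*}=\int(K(\chi_{R_*}-\chi_\rho))(z-x)\,\mu(dz)$, so \eqref{eq:nu} gives
\[
H_\rho(x)=\frac{S_n(x)}{4\sqrt\pi}-\beta_\rho(x)+H_{R_*}(x)+\int f(z-x)\,\Pi(dz)+O(a).
\]
The third and fourth terms are the coarse scales. By \eqref{eq:four} and $\E|\omega_q|^2=1$, we have $\E\|H_{R_*}\|_\infty\le C$. The function $f$ has integral zero, $\|f\|_\infty\le C_r/L$, and $\|f(\cdot-x)-f(\cdot-x')\|_2^2\le C_r|x-x'|/L$. By \eqref{eq:camp} and Lemma \ref{lem:chain}, the maximum over $\X$ of the modulus of the fourth term has expectation at most $C_r$. Since $\Xi\ge1$, Markov's inequality completes the proof.
\end{proof}

\section{First moment estimates}\label{sec:first}

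We drop $x$ from the notation when it is fixed. Let $I(u)=\frac1{2\pi}\int_0^{2\pi}e^{u\cos\phi}d\phi$. This function is increasing on $[0,\infty)$, and $I(u)\asymp e^u(1+u)^{-1/2}$. For $u,v\ge0$,
\begin{equation}\label{eq:I}
c\,e^v(1+v)^{-1/2}I(u)\le I(u+v)\le e^vI(u).
\end{equation}
For $0\le k\le n$ put
\[
b_k=4k+\frac12\log(k+1)-\frac32\log\frac{n+1}{n-k+1},\qquad w_k=\min(k,n-k)^{1/4}.
\]
A curve of this form is used in \cite{Mal}. It is increasing, $3k\le b_k\le5k$, and $b_n=4n-\log(n+1)$. Moreover,
\begin{equation}\label{eq:Ib}
I(b_k)\asymp e^{4k}\Big(\frac{n-k+1}{n+1}\Big)^{3/2}\ge e^{4k}(1+k)^{-3/2}.
\end{equation}

For a unit vector $\theta$, let $\Q_\theta$ be the law under which each annulus $A_k$ under consideration is weighted by $e^{\theta\cdot Y_k}/\E e^{\theta\cdot Y_k}$. The annuli remain independent. On $A_k$ the process is Poisson with intensity $\exp(4\sqrt\pi\,\theta\cdot K(z-x))$, and $|K(z-x)|\le e^{k-n}$ there. By \eqref{eq:camp}, $\log\E e^{\theta\cdot Y_k}=2+O(e^{k-n})$, independently of $\theta$.

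Under $\Q_\theta$ the increment $Y_k$ has mean $4\theta+O(e^{k-n})$ and covariance $4\,\mathrm{Id}+O(e^{k-n})$, and its L\'evy measure has third absolute moment $O(e^{k-n})$. Let $G$ be a standard Gaussian vector. Lindeberg's replacement argument gives
\[
|\E_{\Q_\theta}f(Y_k)-\E f(4\theta+2G)|\le Ce^{k-n}\max_{1\le j\le3}\|\nabla^jf\|_\infty .
\]
Mollify Lipschitz functions at scale $e^{(k-n)/3}$ and use Kantorovich duality. On an enlarged space we can then write
\begin{equation}\label{eq:coup}
Y_k=4\theta+2G_k+\varepsilon_k,\qquad\E_{\Q_\theta}|\varepsilon_k|\le Ce^{(k-n)/3},
\end{equation}
where the $G_k$ are standard Gaussian and the pairs $(\Pi|_{A_k},G_k)$ are independent. By Cauchy--Schwarz, the $Y_k$ and $\xi_k$ remain light under $\Q_\theta$.

We need the standard ballot estimates with a curved barrier; see \cite{Bra} and \cite[Section 2]{Mal}. Let $W$ be a Brownian motion and $m\ge1$. Let $f$ satisfy $f(0)=0$ and $|f(s)-f(t)|\le C_0|s-t|^{1/4}$ on $[0,m]$. Then, for $a,v\ge0$ and with constants depending only on $C_0$,
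\begin{align}
\P\big(W_t\le a+f(t)\ \forall t\le m,\ W_m\ge a+f(m)-v\big)&\le C(1+a)^2(1+v)^3m^{-3/2},\label{eq:bu}\\
\P\big(W_t\le1+f(t)\ \forall t\le m,\ W_m\ge f(m)-1\big)&\ge c\,m^{-3/2}.\label{eq:bl}
\end{align}
For integer $m$, the bound \eqref{eq:bu} remains true if the barrier is imposed only at integer times. Indeed, the bridges on the intervals $[l,l+1]$ are independent of the values at the integers, and with probability at least $c$ they all stay below $1+\min(l,m-l-1)^{1/4}$. One then applies \eqref{eq:bu} to the raised barrier.

\begin{lemma}\label{lem:U}
Let $0\le i\le i+m\le n$ and $\Sigma_l=S_{i+l}-S_i$. Let $g_0,\dots,g_m\ge0$ satisfy $|g_l-g_{l'}-4(l-l')|\le C_0|l-l'|^{1/4}$. Let $p\in\R^2$, $a=g_0-|p|\ge0$ and $v\ge0$. Then
\[
\P\big(|p+\Sigma_l|\le g_l\ \forall l\le m,\ |p+\Sigma_m|\ge g_m-v\big)\le C\,\frac{(1+a)^2(1+v)^3}{(1+m)^{3/2}}\;e^{2m+v}\,\frac{I(|p|)}{I(g_m)} .
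\]
\end{lemma}

\begin{proof}
Call the event $E$ and put $Z=p+\Sigma_m$. Define $\Q$ by choosing $\theta$ with density $e^{\theta\cdot p}/I(|p|)$ with respect to the uniform law on the circle, and then using $\Q_\theta$ on the $m$ annuli involved. The law of $\Pi$ under $\Q$ has density
\begin{equation}\label{eq:dens}
\frac{I(|Z|)}{c_mI(|p|)},\qquad\text{where } c_m=\E e^{\theta\cdot\Sigma_m}\asymp e^{2m}.
\end{equation}
On $E$ we have $I(|Z|)\ge e^{-v}I(g_m)$. It thus suffices to prove $\Q(E)\le C(1+a)^2(1+v)^3(1+m)^{-3/2}$. We may assume that $m$ is large and $v\le m$, so that $|Z|\ge|p|+m$ on $E$.

A superscript $\perp$ denotes the component orthogonal to $\theta$. The variable $\tau=|p|-\theta\cdot p$ has all its $\Q$-moments bounded uniformly in $p$, and $(p^\perp)^2\le2|p|\tau$. Also $\Q(\theta\cdot Z<0)\le\E_\Q e^{-\theta\cdot Z}\le1/c_m$. On $E'=E\cap\{\theta\cdot Z\ge0\}$,
\begin{equation}\label{eq:proj}
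\theta\cdot Z\ge|Z|-(Z^\perp)^2/|Z|\ge g_m-v-4\tau-2(\Sigma_m^\perp)^2/m .
\end{equation}

For $1\le j\le m$ let $E_j=\{|\varepsilon_{i+m-j+1}|>e^{-j/6}\}$, and let $E_0$ be the whole space. By \eqref{eq:coup}, $\Q(E_j)\le Ce^{-j/6}$. Let $J$ be the largest $j$ for which $E_j$ occurs. Then $\Q(J>m/2)\le Ce^{-m/12}$.

Fix $j\le m/2$ and put $m'=m-j$. Let $W_l$ and $W_l^\perp$ be the components of $G_{i+1}+\dots+G_{i+l}$ along $\theta$ and orthogonal to it. On $\{J=j\}$ the moduli of the first $m'$ errors add up to at most $C$. Put $f(l)=g_l-g_0-4l$. By \eqref{eq:proj}, on $E'\cap\{J=j\}$ we have
\[
2W_l\le a'+f(l)\quad(l\le m'),\qquad 2W_{m'}\ge a'+f(m')-v',
\]
where
\[
a'=a+\tau+C,\qquad v'=v+C\big(1+\tau+|\Sigma_m-\Sigma_{m'}|^2+(W^\perp_{m'})^2/m\big).
\]
Given $\theta$, the walk $(W_l)_{l\le m'}$ is independent of $(E_j,a',v')$. By \eqref{eq:bu} and Cauchy--Schwarz,
\[
\Q(E'\cap\{J=j\})\le C(1+a)^2(1+v)^3m^{-3/2}(1+j)^6e^{-j/12}.
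\]
Summing over $j$ proves the lemma.
\end{proof}

We now show that adding local errors raises the maximum of the field by a bounded amount only.

\begin{proposition}\label{prop:up}
Let $\Xi(x)$ be local errors at $(x,n)$, $x\in\X$. For $u\ge1$,
\[
\P\Big(\max_{x\in\X}\big(|S_n(x)|+\Xi(x)\big)>b_n+u\Big)\le Ce^{2r}e^{-u/4},
\]
where $C$ depends only on the constants in \eqref{eq:loc}.
\end{proposition}

\begin{proof}
Put $g_k=b_k+w_k+u$. We claim that, for $1\le k\le n$ and every local error $\Xi$ at $(x,k)$,
\begin{equation}\label{eq:cross}
\P\big(|S_i|\le g_i\ \forall i<k,\ |S_k|+\Xi>g_k\big)\le Ce^{-u/4}e^{-2k-w_k/2}.
\end{equation}
On this event there is $j\ge1$ with $\Xi_j>0$ and $|S_k|+\Xi_j>g_k$. Let $k'=(k-j)_+$. Then $|S_{k'}|\ge g_{k'}-v$, where $v=\Xi_j+|S_k-S_{k'}|$. The pair $(\Xi_j,v)$ is independent of $S_0,\dots,S_{k'}$. Condition on it, and use Lemma \ref{lem:U} with $p=0$, together with \eqref{eq:I} and \eqref{eq:Ib}. The contribution of $j$ is at most
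\[
Ce^{-u/4}e^{-2k'-w_{k'}/2}\,\E[e^{2v};\Xi_j>0]\le Ce^{-u/4}e^{-2k-w_k/2}\,e^{3j}\,\E[e^{2v};\Xi_j>0].
\]
We have $\E e^{4|S_k-S_{k'}|}\le e^{Cj}$. By Cauchy--Schwarz and \eqref{eq:loc}, the sum over $j$ converges. This proves \eqref{eq:cross}.

Suppose that $|S_k(x')|>g_k$ for some $x'\in\X$, and take $k$ minimal. Fix an $e^{n-k}$-net of $\X$ with at most $Ce^{2r+2k}$ points. By Lemma \ref{lem:xi}, the event in \eqref{eq:cross} occurs at a point of the net, with $\Xi$ equal to the right side of \eqref{eq:xi}. The probability that the barrier is crossed somewhere is therefore at most
\[
Ce^{2r}e^{-u/4}\sum_ke^{-w_k/2}\le Ce^{2r}e^{-u/4}.
\]
If it is crossed nowhere, we apply \eqref{eq:cross} with $k=n$ to the given errors and sum over $x\in\X$.
\end{proof}

We next define the high points to be counted. For a constant $C_1$, let $\G_x$ be the event that
\begin{gather}
|S_k(x)|\le b_k-w_k+C_1\quad(0\le k\le n),\qquad|S_n(x)|\ge b_n-C_1,\label{eq:G1}\\
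\xi_l(x)\le C_1+\min(l,n+1-l)^{1/8}\quad(0\le l\le n+1).\label{eq:G2}
\end{gather}

\begin{lemma}\label{lem:low}
There is an absolute constant $C_1$ for which $\P(\G_x)\ge ce^{-2n}$. The event \eqref{eq:G1} has probability at most $Ce^{-2n}$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{lem:U} and \eqref{eq:Ib}. For the lower bound, by \eqref{eq:dens} with $p=0$ and by \eqref{eq:Ib}, it suffices to show $\Q_\theta(\G_x)\ge cn^{-3/2}$ for every $\theta$. Let $W_k,W_k^\perp$ be the components of $G_1+\dots+G_k$, and put
\[
\mathcal B=\{4k+2W_k\le b_k-2w_k+2\ \ \forall k\le n,\quad 4n+2W_n\ge b_n-2\}.
\]
By \eqref{eq:bl}, $\Q_\theta(\mathcal B)\ge cn^{-3/2}$.

Let $E$ be an event determined by the annuli and Gaussian vectors with indices in $[0,j]$, or by those with indices in $[n+1-j,n+1]$. Then
\begin{equation}\label{eq:cond}
\Q_\theta(E\mid\mathcal B)\le C(1+j)^3\,\Q_\theta(E)^{1/2}.
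\end{equation}
For $j>n/2$ this is immediate. For $j\le n/2$, condition on these variables, apply \eqref{eq:bu} to the other $n-j$ steps, and use Cauchy--Schwarz.

For $t\ge1$ consider the events
\begin{gather*}
\{4k+2W_k<-t\},\qquad\{|\varepsilon_k|>te^{(k-n)/6}\},\\
\{\xi_l>t+\min(l,n+1-l)^{1/8}\},\qquad\{4(W_k^\perp)^2>k(t+w_k)\}.
\end{gather*}
Their probabilities are at most $e^{-2k-t}$, $Ct^{-1}e^{(k-n)/6}$, $C\exp(-t-\min(l,n+1-l)^{1/8})$ and $2e^{-(t+w_k)/8}$, respectively. We apply \eqref{eq:cond} to the first three. The fourth is independent of $\mathcal B$. For a large absolute $t$, the union of all these events has conditional probability at most $1/2$ given $\mathcal B$.

On the rest of $\mathcal B$ we have $\sum_k|\varepsilon_k|\le7t$. Put $\bar b_k=b_k-2w_k+9t\ge k+9t$. Then $|\theta\cdot S_k|\le\bar b_k$ and $(S_k^\perp)^2\le2k(t+w_k)+98t^2$. Hence
\[
|S_k|\le\bar b_k+\frac{(S_k^\perp)^2}{2\bar b_k}\le b_k-w_k+16t,\qquad|S_n|\ge\theta\cdot S_n\ge b_n-9t .
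\]
Thus $\G_x$ holds with $C_1=16t$.
\end{proof}

\section{Branching approximation and second moment estimates}\label{sec:second}

\subsection{Two points}
The walks at two points nearly agree until the radius of the annuli reaches their distance. Afterwards their increments are independent.

\begin{lemma}\label{lem:two}
Let $0\le k\le n$ and let $x,x'\in\X$ satisfy $e^{n-k}\le|x-x'|\le e^{n-k+1}$. Then
\[
\P(\G_x\cap\G_{x'})\le Ce^{-4n+2k-w_k/4}.
\]
\end{lemma}

\begin{proof}
Put $k^-=(k-2)_+$, $k^+=\min(k+1,n)$ and $m=n-k^+$. Let $\Sigma_l=S_{k^++l}(x)-S_{k^+}(x)$, and define $\Sigma'_l$ in the same way at $x'$. These two walks, when not trivial, depend on disjoint discs inside $B(x,e^{n-k+2})$. So $(S_i(x))_{i\le k^-}$, $\Sigma$ and $\Sigma'$ are independent.

Let $p=S_{k^-}(x)$ and write $|p|=b_{k^-}+C_1-v$. On $\G_x$ we have $v\ge w_{k^-}\ge w_k-2$. By \eqref{eq:G2} and Lemma \ref{lem:xi}, both $S_{k^+}(x)$ and $S_{k^+}(x')$ are at distance at most
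\[
C(1+\min(k,n-k)^{1/8})\le\delta:=C_2+w_k/8
\]
from $p$, where $C_2$ is an absolute constant. Hence, on $\G_x\cap\G_{x'}$,
\[
|p+\Sigma_l|\le b_{k^++l}+C_1+\delta\quad(l\le m),\qquad|p+\Sigma_m|\ge b_n-C_1-\delta,
\]
and the same holds for $\Sigma'$. By Lemma \ref{lem:U}, \eqref{eq:I} and \eqref{eq:Ib}, each of these two events has conditional probability at most
\[
C(1+v)^6e^{2\delta-v}\frac{e^{2m}}{(1+m)^{3/2}}\frac{I(b_k)}{I(b_n)}\le C(1+v)^6e^{w_k/4-v}e^{-2(n-k)}.
\]
Lemma \ref{lem:U} also shows that, for an integer $j\ge0$,
\[
\P\big(|S_i(x)|\le b_i+C_1\ \forall i\le k^-,\ j\le v<j+1\big)\le C(1+j)^3e^{j-2k}.
\]
Altogether,
\[
\P(\G_x\cap\G_{x'})\le Ce^{-4n+2k+w_k/2}\sum_{j\ge(w_k-3)_+}(1+j)^{15}e^{-j}\le Ce^{-4n+2k-w_k/4}.\qedhere
\]
\end{proof}

\subsection{Second moment computation}
Let $\mathcal Z=\sum_{x\in\X}\1_{\G_x}$ be the number of high points.

\begin{proposition}\label{prop:conc}
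For every $\epsilon>0$,
\[
\P\Big(\Big|\frac{\mathcal Z}{\E\mathcal Z}-1\Big|>\epsilon\Big)\le C\epsilon^{-2}e^{-2r}.
\]
\end{proposition}

\begin{proof}
Since $|\X|\asymp e^{2n+2r}$, Lemma \ref{lem:low} gives $\E\mathcal Z\ge ce^{2r}$. Fix $x$ and sum $\operatorname{Cov}(\1_{\G_x},\1_{\G_{x'}})$ over $x'$, according to the distance on the torus. The term $x'=x$ is at most $Ce^{-2n}$. By Lemma \ref{lem:two}, the other points within distance $e^{n+1}$ contribute at most
\[
C\sum_{k=0}^ne^{2(n-k)}e^{-4n+2k-w_k/4}\le Ce^{-2n}.
\]
At distances in $(e^{n+1},2e^{n+3}]$ the events \eqref{eq:G1} at $x$ and $x'$ are independent, so these points contribute at most $Ce^{2n}e^{-4n}$. At larger distances $\G_x$ and $\G_{x'}$ are independent. Thus $\operatorname{Var}\mathcal Z\le Ce^{2r}$, and Chebyshev's inequality applies.
\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{sec:max}

\begin{proof}
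Let $\epsilon>0$. By Proposition \ref{prop:conc} we can fix $r$ so that $\P(\mathcal Z=0)\le\epsilon$. Take $\Xi$ and $C_*$ from Proposition \ref{prop:comp}. By Proposition \ref{prop:up} we can then fix $u$ so that
\begin{equation}\label{eq:fin}
|S_n(x_0)|+2C_*\Xi(x_0)\le b_n+u\qquad\text{for all }x_0\in\X
\end{equation}
with probability at least $1-\epsilon$. We work on the intersection of the three good events.

For every $(y,x)\in\Gamma$ there is a grid point within distance $2$ of $x$. Hence $4\sqrt\pi|x-y|\le b_n+u$.

Conversely, since $\mathcal Z>0$, there is $x_0\in\X$ with $|S_n(x_0)|\ge b_n-C_1$. At this point \eqref{eq:fin} forces $C_*\Xi(x_0)\le(u+C_1)/2$. If $(y_0,x_0)\in\Gamma$, it follows that $4\sqrt\pi|x_0-y_0|\ge b_n-2C_1-u$.

By \eqref{eq:MG}, for large $N$ we have $|4\sqrt{\pi N}M_N-b_n|\le u+2C_1$ with probability at least $1-3\epsilon$. Finally, $b_n=2\log N-\log\log N+O_r(1)$.
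\end{proof}

\section{Proof of Theorem \ref{thm:cost}}\label{sec:cost}

In this section $A\lesssim B$ means $A\le(\log L)^CB$. Let $\rho=\log L$. Call $\mu$ \emph{tame} if $|\mu(Q)-R^2|\le\rho R$ for all dyadic squares of side $R\ge\rho$. The bound \eqref{eq:bern} also holds for $\mu$, so tameness fails with probability at most $CL^2e^{-c\log^2L}$. Since $|D|\le L$ and $|\omega_q|\le L$ always, this event is negligible in all the moments below.

A tame $\mu$ is $(\rho,1)$-regular at every point. In the proof of Lemma \ref{lem:test}, at most $C\log L$ terms now contribute, each by at most $C\rho R^2\Lip(f)$. Applying this to $F_R$ and $\nabla F_R$ gives $|h_R|+R|\nabla h_R|\lesssim1$ for $R\ge\rho$. For $R\ge L^2$ we also have \eqref{eq:four}. Together with Proposition \ref{prop:lin} this shows that, everywhere and for all $s\ge\rho$,
\begin{equation}\label{eq:tame}
|H_s|+s|\nabla H_s|\lesssim1,\qquad|D|\lesssim1,\qquad|\eta_s*D-H_s|\lesssim s^{-1/2}.
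\end{equation}

Take $s=L^{1/10}$. Let $\mathcal E(y)$ be the average over $B(y,s^2)$ of the local variance $\eta_s*|D|^2-|\eta_s*D|^2$. Write $\langle\cdot\rangle$ for the average over the torus. Then $\mathcal C_N=\langle|D|^2\rangle=\langle|\eta_s*D|^2\rangle+\langle\mathcal E\rangle$. We have $\widehat F_R(\xi)=\xi(\widehat\eta_R(\xi)-\widehat\eta_{2R}(\xi))/(2\pi i|\xi|^2)$. So \eqref{eq:four}, \eqref{eq:tame} and Parseval's identity give, for tame $\mu$,
\begin{equation}\label{eq:split}
\Big|\,\mathcal C_N-\sum_{q\ne0}\frac{\widehat\eta_1(sq/L)^2}{4\pi^2|q|^2}|\omega_q|^2-\langle\mathcal E\rangle\Big|\lesssim s^{-1/2}.
\end{equation}

From here on $N'$ is an integer with $N\le N'\le N^2$, and primes refer to a configuration of $N'$ points on the torus of side $L'=\sqrt{N'}$. We keep the same $s$. The bounds \eqref{eq:tame} and \eqref{eq:split} then hold for the primed objects too. The next lemma says that the fine part of the cost is determined locally. Deriving stability of optimal maps from the duality gap is an idea of Ambrosio; see \cite{Gig}.

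\begin{lemma}\label{lem:stab}
If $\mu$ and $\mu'$ are tame and agree on $B(y,s^3)$, then $|\mathcal E(y)-\mathcal E'(y)|\lesssim s^{-1/4}$.
\end{lemma}

\begin{proof}
Centre the disc at $0$ and put $R=s^2$. The terms of $H_s$ and $H_s'$ with scale at most $s^3/8$ agree on $B(0,s^3/2)$. Hence $|\nabla(H_s-H_s')|\lesssim s^{-3}$ there. Put
\[
p=H_s(0)-H_s'(0),\qquad\tilde\Phi=\Phi'(\cdot+p),\qquad T=\nabla\Phi,\qquad\tilde T=\nabla\tilde\Phi .
\]
The maps $T$ and $\tilde T$ push $\Leb$ to $\mu$ and $\mu'$. By \eqref{eq:tame}, they move points by $\lesssim1$, and $|\eta_s*(T-\tilde T)|\lesssim s^{-1/2}$ on $B(0,10R)$. Convolution with $\eta_s$ changes $\Phi-\tilde\Phi$ by $\lesssim s$. After adding a constant to $\tilde\Phi$, we thus have $|\Phi-\tilde\Phi|\lesssim Rs^{-1/2}$ on $B(0,10R)$.

Let $\Psi,\tilde\Psi$ be the Legendre transforms and $v=\Psi-\tilde\Psi$. At points of $B(0,9R)$, the suprema defining them are attained in $B(0,10R)$. So $|v|\lesssim Rs^{-1/2}$ on $B(0,9R)$. For a.e.\ $y$,
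\[
\Delta(y):=v(\tilde Ty)-v(Ty)=\big[\Phi(y)+\Psi(\tilde Ty)-y\cdot\tilde Ty\big]+\big[\tilde\Phi(y)+\tilde\Psi(Ty)-y\cdot Ty\big],
\]
and both brackets are nonnegative. Let $\phi\ge0$ be $1/R$-Lipschitz, equal to $1$ on $B(0,4R)$ and to $0$ outside $B(0,5R)$. Since $\int\phi v\,d\mu=\int\phi v\,d\mu'$,
\begin{equation}\label{eq:gap}
\int_{B(0,3R)}\Delta\le\int\phi(Ty)\Delta(y)\,dy=\int\big(\phi(Ty)-\phi(\tilde Ty)\big)v(\tilde Ty)\,dy\lesssim R^2s^{-1/2}.
\end{equation}

Let $\mathbf e$ be one of the four unit coordinate directions, and let $0<t\le1$. Using $y+t\mathbf e$ in the supremum defining $\Psi(\tilde Ty)$, and then the convexity of $\Phi$, we get $\Delta(y)\ge t\mathbf e\cdot(\tilde Ty-T(y+t\mathbf e))$. Therefore
\[
\mathbf e\cdot(\tilde Ty-Ty)\le\Delta(y)/t+\mathbf e\cdot\big(T(y+t\mathbf e)-Ty\big).
\]
Both terms on the right are nonnegative. The integral of the last one over $[-2R,2R]^2$ telescopes along lines parallel to $\mathbf e$, and is at most $CtR^2$. Take $t=s^{-1/4}$ and sum over $\mathbf e$. By \eqref{eq:gap}, the average of $|T-\tilde T|$ over this square is $\lesssim s^{-1/4}$.

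The local variance of $\tilde T-\mathrm{id}=p+D'(\cdot+p)$ is that of $D'$, translated by $p$. Since all displacements are $\lesssim1$, we obtain $|\mathcal E(0)-\mathcal E'(p)|\lesssim s^{-1/4}$. Finally, $|\mathcal E'(p)-\mathcal E'(0)|\lesssim1/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cost}]
By Le Cam's inequality, the restriction of $\mu$ or $\mu'$ to a union of two discs of radius $s^3$ is within total variation distance $Cs^{12}/L^2=CL^{-4/5}$ of a Poisson process of intensity one. All fixed moments of $\mathcal E(y)$ are $\lesssim1$.

We begin with the mean. Couple $\mu$ and $\mu'$ so that they agree on $B(0,s^3)$ with probability at least $1-CL^{-4/5}$. Lemma \ref{lem:stab} and translation invariance give $|\E\langle\mathcal E\rangle-\E\langle\mathcal E'\rangle|\lesssim s^{-1/4}$. Put
\[
\sigma(t)=\sum_{q\ne0}\frac{\widehat\eta_1(q/t)^2}{4\pi^2|q|^2},\qquad\psi(\xi)=-\frac{\xi\cdot\nabla(\widehat\eta_1^{\,2})(\xi)}{4\pi^2|\xi|^2}.
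\]
The function $\psi$ is Schwartz and has integral $1/2\pi$. Hence $t\sigma'(t)=t^{-2}\sum_{q\ne0}\psi(q/t)=1/2\pi+O(t^{-2})$. Let $a_N=\E\,\mathcal C_N-(\log N)/4\pi$. Taking expectations in \eqref{eq:split}, we find
\[
|a_N-a_{N'}|\lesssim s^{-1/4}=N^{-1/80}\qquad\text{for }N\le N'\le N^2 .
\]
Iterating along $N,N^2,N^4,\dots$ shows that $(a_N)$ is Cauchy, and that $a_N=c_*+O(N^{-1/100})$.

Next we show that the fine part concentrates. Let $\bar{\mathcal E}(y)$ be the conditional expectation of $\mathcal E(y)$ given the points in $B(y,s^3)$. Lemma \ref{lem:stab}, applied to two conditionally independent copies, gives $\|\mathcal E(y)-\bar{\mathcal E}(y)\|_2\lesssim s^{-1/4}$. If the discs around $y$ and $y'$ are disjoint on the torus, the total variation bound and the fourth moments give $|\operatorname{Cov}(\bar{\mathcal E}(y),\bar{\mathcal E}(y'))|\lesssim L^{-2/5}$. The other pairs form a fraction $O(s^6/L^2)$ of all pairs. Thus $\operatorname{Var}\langle\mathcal E\rangle\to0$, and \eqref{eq:split} yields
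\[
\mathcal C_N-\E\,\mathcal C_N=\sum_{q\ne0}\frac{\widehat\eta_1(sq/L)^2}{4\pi^2|q|^2}\big(|\omega_q|^2-1\big)+o(1)\qquad\text{in }L^2 .
\]

Expanding the squares gives $\operatorname{Cov}(|\omega_q|^2,|\omega_{q'}|^2)=(1-1/N)\1\{q=\pm q'\}$. So the modes $|q|>e^r$ contribute a variance of at most $Ce^{-2r}$, uniformly in $N$. For fixed $r$, the central limit theorem shows that the variables $|\omega_q|^2$ with $0<|q|\le e^r$ converge jointly to independent exponential variables of mean one, one for each pair $\pm q$. Since $\widehat\eta_1(sq/L)\to1$, the theorem follows by letting $N\to\infty$ and then $r\to\infty$.
\end{proof}

\end{document}
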